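\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{mathtools,amssymb,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cla}[Thm]{Claim}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Dc}{\bar{D}}
\newcommand{\K}{{S^1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\CAT}{\textnormal{CAT}}
\newcommand{\id}{\textnormal{id}}
\DeclareMathOperator{\cp}{cap}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title{Saddle discs in CAT(0) spaces and their intrinsic curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
A continuous disc in a $\CAT(0)$ space is called saddle if each of its pieces lies in the closed convex hull of the boundary of that piece. We prove that the intrinsic metric of a saddle disc in a $\CAT(\kappa)$ space, $\kappa\leq 0$, is $\CAT(\kappa)$. No regularity is assumed of the disc or of the ambient space. The result contains the known curvature bounds for ruled, harmonic and minimal discs, as well as Shefel's conjecture. It also yields the sharp isoperimetric inequality for saddle discs in all $\CAT(0)$ spaces.
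\end{abstract}
\maketitle

\section{Introduction}
\subsection{Main result}
By the Gauss equation a smooth saddle surface inherits every upper curvature bound of the surrounding Riemannian manifold. Both the hypothesis and the conclusion make sense for continuous surfaces in metric spaces. So it is natural to ask whether the implication holds in this generality.

Alexandrov proved it for ruled surfaces \cite{Ale57}. For minimal discs it is due to Mese \cite{Mes01} and Lytchak--Wenger \cite{LW18}. Petrunin and Stadler extended these results to all metric minimizing discs \cite{PS19a}. In each case the surface has a minimizing property, which even smooth saddle surfaces in $\R^4$ may lack near every point \cite{Koh26}. Without such a property much less is available. Shefel treated saddle maps into $\R^2$ and saddle graphs in $\R^3$ \cite{She64,She65}, and Kalikakis treated graphs in the other three dimensional space forms \cite{Kal02}. The case of general saddle discs in $\R^3$ is Shefel's conjecture, see \cite[section~10]{PS19a}. In this article we answer the question for arbitrary $\CAT(0)$ targets.

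Let $D\subset\R^2$ be the open unit disc and $Y$ a complete $\CAT(0)$ space. We call a continuous map $f:\Dc\to Y$ a \textit{saddle disc} if for every open $U\subset D$ the set $f(U)$ lies in the closed convex hull of $f(\partial U)$, compare \cite{Kal05}. For $Y=\R^n$ this is the classical condition that no hyperplane cuts off a cap. As in \cite{PS19a} and \cite{Cre19} let $|Z_f|$ be the metric space associated to the semimetric
\[
|d_f|(x,x'):=\inf\{\diam f(C)\ |\ C\subset\Dc\text{ connected},\ x,x'\in C\}.
\]
The \textit{intrinsic disc} $X_f$ is $|Z_f|$ endowed with its length metric. If $f$ is light, for example an embedding, then $X_f$ is just $\Dc$ with the distance $\inf l(f\circ c)$, where $c$ runs over the paths joining two points. Distances in $X_f$ may be infinite. The classes of points at finite distance are called \textit{metric components}.

A space $Z$ is a \textit{disc retract} with boundary curve $\gamma:\K\to Z$ if the mapping cylinder $Z_\gamma$ is a closed disc.

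\begin{Thm}\label{t1}
Let $\kappa\leq0$, let $Y$ be a complete $\CAT(\kappa)$ space and $f:\Dc\to Y$ a saddle disc. Then every metric component of $X_f$ is a complete $\CAT(\kappa)$ space.

If $f_{|\K}$ has length $L<\infty$, then $X_f$ is a compact $\CAT(\kappa)$ disc retract with a boundary curve of length $L$, and
\[
\mathcal H^2(f(\Dc))\leq\mathcal H^2(X_f)\leq\frac{L^2}{4\pi}.
\]
\end{Thm}

So saddle discs with rectifiable boundary belong to the compact class $\mathcal E(L,(4\pi)^{-1})$ of disc retracts which Creutz introduced in \cite{Cre19} to compactify the space of minimal discs. Convexity of the metric of $Y$ would not suffice. Indeed Burago and Ivanov realized every Finsler surface locally as a saddle surface in a normed space \cite{BI11}. We do not treat positive curvature bounds.

\subsection{Byproducts}
We call $u:\Dc\to Y$ a \textit{saddle graph} if $(\id,u):\Dc\to\R^2\times Y$ is a saddle disc. Up to reparametrization every saddle disc is of this kind.

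\begin{Thm}\label{t2}
Let $f$ be a saddle disc in a complete $\CAT(0)$ space. Then there are homeomorphisms $j_k$ of $\Dc$, equal to the identity on $\K$, such that $f\circ j_k$ converges uniformly to a saddle graph $u$. If $f_{|\K}$ is Lipschitz, then $u$ is locally Lipschitz in $D$.
\end{Thm}

We derive theorem~\ref{t1} from the following approximation result.

\begin{Thm}\label{t3}
Let $f$ be a saddle disc in a complete $\CAT(0)$ space $Y$ such that $f_{|\K}$ is Lipschitz. Then there are piecewise Euclidean $\CAT(0)$ discs $M_k$, homeomorphisms $\iota_k:\Dc\to M_k$ and $1$-Lipschitz maps $f_k:M_k\to Y$ such that $f_k\circ\iota_k\to f$ uniformly. The curves $\iota_{k|\K}$ are uniformly Lipschitz and $\limsup l(\iota_{k|I})\leq l(f_{|I})$ for every arc $I\subset\K$.
\end{Thm}

\subsection{Outline of the proof}
A smooth strictly saddle surface is harmonic for some elliptic operator, which in general is not symmetric. We recover an approximate version of this operator from the convex hull property.

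In section~\ref{s2} we use Perron's method to add real coordinates to a saddle disc. We also prove a maximum principle for pairs of points, in the spirit of S\l odkowski's results on products of local maximum sets \cite{Slo86}. It replaces the linear functions which $Y$ lacks.

Section~\ref{s3} contains the proof of theorem~\ref{t2}. Its models are the Rad\'o--von Neumann gradient bound for real valued saddle graphs \cite{vN31} and the monotonicity theorem of \cite{PS19b}.

In section~\ref{s4} we run a martingale, in the sense of Sturm \cite{Stu02}, along the graph and mollify its covariance. Averaging covariances in this way is familiar from \cite{Gyo86}. A commutator estimate of DiPerna--Lions type \cite{DL89} shows that the harmonic maps of the resulting operators converge to $u$. Their discretizations span $\CAT(0)$ discs by the angle argument of \cite{PS19a}. In section~\ref{s5} we pass to the limit.

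\section{Saddle maps and saddle sets}\label{s2}
\subsection{Reminder: CAT(0) spaces}
All $\CAT(0)$ spaces are complete and all convex functions are continuous. For the following facts see \cite{BH99} and \cite{Stu03}. Any four points satisfy
\begin{equation}\label{quad}
|d^2(x',y')-d^2(x',y)-d^2(x,y')+d^2(x,y)|\leq2\,d(x,x')\,d(y,y').
\end{equation}
The barycenter $b$ of a finitely supported probability measure $\mu$ is characterized by each of the conditions
\begin{align}
\int d^2(x,y)\,d\mu(x)&\geq d^2(b,y)+\int d^2(b,x)\,d\mu(x)&&\text{for all }y,\label{var}\\
\int d(b,x)\cos\angle_b(x,y)\,d\mu(x)&\leq0&&\text{for all }y\neq b.\label{ang}
\end{align}
Barycenters satisfy Jensen's inequality and are computed componentwise in products. The distance of two barycenters is at most the mean distance under any coupling of the measures.

A \textit{geodesic combination} of finitely many points is obtained by repeatedly taking barycenters of two points with positive weights. The same operations applied to Dirac measures give the \textit{weights} of the combination. With these weights Jensen's inequality holds, and moving the points moves the combination by at most the mean displacement. The convex hull of a set consists of the geodesic combinations of its points.

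By Reshetnyak's majorization theorem \cite{Res68} every closed rectifiable curve is the image of the boundary of a plane convex set under a $1$-Lipschitz map of that set which preserves arc length on the boundary. For a geodesic triangle one may take the filled comparison triangle.

Finally, the squared metric differential of a Lipschitz map $v$ from a plane domain to a $\CAT(0)$ space is almost everywhere a quadratic form $g_v$, see \cite{KS93} and \cite[section~11]{LW17}.

\subsection{Adding coordinates}
For a continuous function $g:\Dc\to\R$ set
\[
\cp(g):=\sup\Big\{\max_{\bar U}g-\max_{\partial U}g\ \Big|\ \emptyset\neq U\subset D\text{ open}\Big\}.
\]
If $c<g(x)-\cp(g)$, then the component of $x$ in $\{g>c\}$ meets $\K$. So $x$ is joined to $\K$ by a path on which $g>c$. We call it an \textit{ascending path}. Conversely, if every $x$ is joined to $\K$ by a path on which $g\geq g(x)-\eps$, then $\cp(g)\leq\eps$.

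We call a continuous map $F:\Dc\to Y$ \textit{$\delta$-saddle} if $\cp(\phi\circ F)\leq\delta$ for all $1$-Lipschitz convex $\phi:Y\to\R$. Equivalently $F(U)$ lies within distance $\delta$ of the closed convex hull of $F(\partial U)$ for all open $U\subset D$. So $0$-saddle means saddle. Moving $F$ uniformly by $\eps$ increases $\delta$ by at most $2\eps$.

We call $g:\Dc\to\R$ \textit{$(R,r)$-convex along $F$} if on every connected set $C$ with $\diam F(C)\leq r$ one has $g=\phi_C\circ F$ for some $R$-Lipschitz convex $\phi_C:Y\to\R$. Such functions are continuous. Any finite valued supremum of them is again $(R,r)$-convex.

\begin{Lem}\label{loc}
Let $R,r,\eps>0$ and let $K\subset Y$ be compact. There is $\delta>0$ such that $\cp(g)\leq\eps$ whenever $g$ is $(R,r)$-convex along a $\delta$-saddle map $F:\Dc\to K$.
\end{Lem}
\begin{proof}
Let $y_1,\dots,y_n$ be an $\frac r{16}$-net in $K$ and $\chi:=\sum d(\cdot,y_i)$. Choose $\sigma>0$ with $\sigma\chi\leq\frac\eps2$ on $K$. Set $G:=g+\sigma\chi\circ F$ and $\delta':=2\delta(R+\sigma n)$. Take $\delta$ so small that $\delta'<\min\{\frac{\sigma r}8,\frac\eps4\}$. It suffices to show $\cp(G)\leq2\delta'$.

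Let $U\subset D$ be open and assume that $G_{|\bar U}$ is maximal at $x\in U$. Let $C$ be the component of $x$ in $U\cap F^{-1}(B(F(x),\frac r2))$. Then $F(x)$ is $2\delta$-close to a geodesic combination of points of $F(\partial C)$. View its weights as a measure $\mu$ on $\partial C$. Jensen's inequality, applied to each summand of $G$, gives $\int G\,d\mu\geq G(x)-\delta'$.

On $\partial C\setminus\partial U$ one has $d(F,F(x))=\frac r2$. Assume $\mu(\partial U)<\frac12$. For the point $y_i$ nearest to $F(x)$ we then get
\[
\int d(F,y_i)\,d\mu\geq d(F(x),y_i)+\frac r8.
\]
Hence $\int G\,d\mu\geq G(x)-\delta'+\frac{\sigma r}8>G(x)$, which is impossible. So $\mu(\partial U)\geq\frac12$ and $\max_{\partial U}G\geq G(x)-2\delta'$.
\end{proof}

\begin{Lem}\label{ext}
Let $F:\Dc\to Y$ be saddle and $\varphi:\K\to[-1,1]^N$ continuous. Then for every $\eps>0$ there is a continuous extension $h:\Dc\to[-2,2]^N$ of $\varphi$ such that $(F,h)$ is $\eps$-saddle.
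\end{Lem}
\begin{proof}
We add one coordinate at a time. So it suffices to prove the following for $N=1$. Given $\eps\in(0,1)$ and a compact set $K$, there is $\delta>0$ such that for every $\delta$-saddle $F:\Dc\to K$ there is an extension $h$ for which $(F,h)$ is $7\eps$-saddle.

Set $R:=1/\eps$ and $r:=\eps^2/4$. Let $\delta\leq\eps$ be given by lemma~\ref{loc} for $2R,r,\eps$. Let $\mathcal P$ be the set of functions $h$ such that $-h$ is $(R,r)$-convex along $F$ and $h\geq\varphi$ on $\K$. It contains the constant $1$, and by lemma~\ref{loc} its elements are at least $-1-\eps$. So $h_0:=\inf\mathcal P$ belongs to $\mathcal P$.

Let $\psi:Y\to\R$ be convex and $R$-Lipschitz. By lemma~\ref{loc} one has $\cp(\psi\circ F-h_0)\leq\eps$. For the other sign let $x\in\Dc$, $G:=\psi\circ F+h_0$ and $c:=G(x)-\eps$. Let $U$ be the component of $x$ in $\{G>c\}$. We claim that
\begin{equation}\label{reach}
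\psi(F(s))+\varphi(s)>c\quad\text{for some }s\in U\cap\K.
\end{equation}
Otherwise set $h':=\min\{h_0,c+\frac\eps2-\psi\circ F\}$ on $U$ and $h':=h_0$ elsewhere. Then $h'\geq\varphi$ on $\K$. Let $C$ be connected with $\diam F(C)\leq r$. If $C\subset U$ or $C\cap U=\emptyset$, then $-h'$ has the required form on $C$. In the remaining case $C$ contains a point where $G=c$. Then $G\leq c+2Rr=c+\frac\eps2$ on $C$, and so $h'=h_0$ on $C$. Hence $h'\in\mathcal P$. This contradicts $h'(x)<h_0(x)$.

To obtain the right boundary values we insert a collar. Set $\sigma(z):=z/\max\{|z|,t\}$, where $t<1$ is so close to $1$ that $F':=F\circ\sigma$ is $\eps$-close to $F$. Let $h:=h_0\circ\sigma$ on $\{|z|\leq t\}$. On each segment $[ts,s]$ with $s\in\K$ let $h$ decrease linearly from $h_0(s)$ to $\varphi(s)$. Then
\begin{equation}\label{both}
\cp(\psi\circ F'\pm h)\leq\eps.
\end{equation}
For the minus sign prolong ascending paths radially through the collar. For the plus sign first move radially to the inner disc if necessary, then go to the point given by \eqref{reach}, and cross the collar there.

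Now let $\Phi:Y\times\R\to\R$ be convex and $1$-Lipschitz. On $Y\times[-2,2]$ one has
\[
\Phi(y,\tau)=\max_{|a|\leq1}\,(a\tau+\phi_a(y)),\qquad\phi_a(y):=\min_{|\tau'|\leq2}\,(\Phi(y,\tau')-a\tau').
\]
Each $\phi_a$ is convex and $1$-Lipschitz. If $|a|\geq\eps$, then $\cp(ah+\phi_a\circ F')\leq\eps$ by \eqref{both}. If $|a|<\eps$, this quantity is at most $\delta+4\eps$. So $(F',h)$ is $5\eps$-saddle and $(F,h)$ is $7\eps$-saddle.
\end{proof}

\subsection{A maximum principle for pairs}
Let $S\subset\Sigma$ be compact subsets of a $\CAT(0)$ space. We call $\Sigma$ a \textit{saddle set relative to $S$} if for every Lipschitz convex $\phi$ every $\xi\in\Sigma$ is joined to $S$ by a continuum in $\Sigma\cap\{\phi\geq\phi(\xi)\}$. Hausdorff limits of ascending paths show that the image of a saddle disc is a saddle set relative to the image of $\K$.

A \textit{web} is the union of a finite family of possibly degenerate geodesic segments. An \textit{end} of the web is a point of it which is not an interior point of any of these segments.

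\begin{Lem}\label{web}
Let $\Sigma$ be a saddle set relative to $S$ and $\eps>0$. Then there is a web at Hausdorff distance at most $2\eps$ from $\Sigma$ whose ends are $\eps$-close to $S$.
\end{Lem}
\begin{proof}
Let $\xi\in\Sigma$ with $d(\xi,S)>\eps$. Then $\xi$ lies in the closed convex hull of $\{\xi'\in\Sigma\,|\,d(\xi,\xi')=\eps\}$. To see this apply the definition to the distance from that hull.

Let $V$ be a finite $\eta$-net in $\Sigma$ and $V_0$ the set of its points which are $\eps$-close to $S$. Each $\xi\in V\setminus V_0$ is $2\eta$-close to a geodesic combination $\Lambda_\xi$ of points of $V$ whose distances from $\xi$ lie in $[\eps-\eta,\eps+\eta]$. The weights of these combinations define a Markov chain on $V$, which we stop on $V_0$. Let $\chi$ be the sum of the distances from the points of a fixed finite $\frac\eps8$-net in $\Sigma$. As in the proof of lemma~\ref{loc}, for small $\eta$ each step increases the expectation of $\chi$ by at least $\frac\eps2$. So the expected number of steps is bounded by a constant $C$ independent of $\eta$.

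For a map $g$ from $V$ to the ambient space define $\Lambda g$ as follows. On $V_0$ it equals $g$. At $\xi\notin V_0$ it is the combination $\Lambda_\xi$ formed with the points $g(\xi')$ in place of $\xi'$. Then $d(\Lambda^{n+1}\id(\xi),\Lambda^n\id(\xi))$ is at most $2\eta$ times the probability that the chain started at $\xi$ has not stopped after $n$ steps. So $\Lambda^n\id$ converges to a fixed point $g$ with $d(g,\id)\leq2C\eta$.

Let $T$ consist of $g(V)$ and all segments used to compute $\Lambda g$. For small $\eta$ it is $2\eps$-close to $\Sigma$. Trace a point of this computation back through the combinations. Either it turns out to be an interior point of a segment, or it coincides with all points from which it is formed. As the chain stops almost surely, it belongs to $V_0$ in the latter case.
\end{proof}

\begin{Lem}\label{pair}
For $i=1,2$ let $\Sigma_i\subset Y_i$ be a saddle set relative to $S_i$, and let $h_i:Y_i\to\R$ be continuous and affine along geodesics. Set
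\[
Q:=\{(\xi_1,\xi_2)\in\Sigma_1\times\Sigma_2\ |\ h_1(\xi_1)=h_2(\xi_2)\}.
\]
If $\Phi:Y_1\times Y_2\to\R$ is convex, then $\Phi_{|Q}$ has no strict local maximum at a point $\xi=(\xi_1,\xi_2)$ with $\xi_1\notin S_1$ and $\xi_2\notin S_2$.
\end{Lem}
\begin{proof}
Let $0<\rho<\min_id(\xi_i,S_i)$. Take webs $T_i^k\to\Sigma_i$ as in lemma~\ref{web} and points $\xi^k\in T^k_1\times T^k_2$ converging to $\xi$. Let $Q_k$ be the compact set of points in $(T_1^k\times T_2^k)\cap\bar B(\xi,\rho)$ at which $h_1-h_2$ has the same value as at $\xi^k$. Among the maximum points of $\Phi_{|Q_k}$ choose one, $\zeta^k$, farthest from $\xi$.

For large $k$ the components of $\zeta^k$ are interior points $c_i(0)$ of unit speed segments $c_i$ in $T^k_i$. Let $a_i$ be the slope of $h_i\circ c_i$ and choose $(b_1,b_2)\neq0$ with $a_1b_1=a_2b_2$. If $d(\zeta^k,\xi)<\rho$, then the geodesic $(c_1(b_1t),c_2(b_2t))$ lies in $Q_k$ for small $|t|$. The function $\Phi$ is constant on it and $d^2(\cdot,\xi)$ is strictly convex. This contradicts the choice of $\zeta^k$.

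So $d(\zeta^k,\xi)=\rho$. A subsequence converges to a point $\zeta\in Q$ with $d(\zeta,\xi)=\rho$ and $\Phi(\zeta)\geq\Phi(\xi)$. As $\rho$ can be arbitrarily small the lemma follows.
\end{proof}

\section{Saddle graphs}\label{s3}
\subsection{Two lemmas on plane topology}
\begin{Lem}\label{wind}
Let $p,q\in\Dc$, let $(g_\theta)_{\theta\in\K}$ be a continuous family in $C^0(\Dc)$ and let $a:\K\to\K$ be continuous. Assume that for every $\theta$ there are a path from $p$ to $a(\theta)$ in $\{g_\theta>0\}$ and a path from $q$ to $\K$ in $\{g_\theta\leq0\}$. Then $a$ has degree zero.
\end{Lem}
\begin{proof}
If $q\in\K$, then $a$ omits $q$. So assume $q\in D$. Let $\Theta(\theta)$ be the increment of $\arg(z-q)$ as $z$ runs from $p$ to $a(\theta)$ in $\{g_\theta>0\}$. Loops in this set do not separate $q$ from infinity. So $\Theta(\theta)$ is independent of the path. Locally in $\theta$ one may use a fixed path followed by a short arc of $\K$, and hence $\Theta$ is continuous. So $a-q$ has a continuous argument.
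\end{proof}

\begin{Lem}\label{homeo}
For every $\eps>0$ there is $\delta>0$ with the following property. If $w:\Dc\to\R^2$ is $\delta$-saddle and $w_{|\K}=\id$, then $|w\circ j-\id|<\eps$ for some homeomorphism $j$ of $\Dc$ with $j_{|\K}=\id$.
\end{Lem}
\begin{proof}
Let $y\in\Dc$ and $w(p),w(q)\in\bar B(y,\delta)$. We first show that $p$ and $q$ lie in the same component of $E:=w^{-1}(\bar B(y,4\delta))$.

For $z\in\Dc\setminus E$ let $e$ be the unit vector in the direction of $w(z)-y$ and set $g:=e\cdot(w-y)$. Then $z$ is joined to $\K$ in $\{g>3\delta\}$. The points $p$ and $q$ are joined to $\K$ in $\{g<3\delta\}$, and this set meets $\K$ in a connected set. So there is a path $\beta$ from $p$ to $q$ in $\{g<3\delta\}$. The increment $\Theta(z)$ of $\arg(\beta-z)$ is the same for all such paths. For $z\notin\Dc$ define $\Theta(z)$ by any path $\beta$ in $\Dc$.

Locally the same $\beta$ can be used. So $\Theta$ is a continuous argument of $\frac{q-z}{p-z}$ on $\R^2\setminus E$. Hence no Jordan curve in $\R^2\setminus E$ separates $p$ from $q$, which proves our assertion.

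Below $C$ denotes universal constants. The image of $w$ contains $\Dc$. So by the assertion every segment $c$ in $\Dc$ has a \textit{lift}, that is a path $\tilde c$ with $|w\circ\tilde c-c|\leq C\delta$. We may prescribe its endpoints among the points whose images are within a fixed multiple of $\delta$ of the endpoints of $c$.

Divide $\Dc$ into convex bricks of diameter less than $\frac\eps2$. To do so use horizontal chords, and vertical segments between consecutive chords which lie in $D$ and have pairwise different abscissae. Take $\delta$ small compared to this pattern.

Lift the chords, keeping their endpoints. After a small perturbation and removal of loops we get disjoint polygonal crosscuts $H_i$ of $\Dc$. Along $H_i$ the map $w$ stays $C\delta$-close to the chord, and its abscissa never drops by more than $C\delta$. Lift each vertical segment to a path between the corresponding crosscuts $H_i$ and $H_{i+1}$. This path avoids $\K$, and we extract from it a simple arc crossing the strip between them. These arcs are disjoint and end on the $H_i$ in the same order as the vertical segments end on the chords.

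By the Schoenflies theorem there is a homeomorphism $j$, equal to the identity on $\K$, which maps the pattern to its lift. For each brick $B$ the set $w(j(\partial B))$ is $C\delta$-close to $B$. As $w$ is $\delta$-saddle the same holds for $w(j(B))$.
\end{proof}

\subsection{Compactness}
\begin{Prop}\label{cpt}
Let $K\subset Y$ be compact and let $u_k:\Dc\to K$ be continuous maps with common boundary values $\gamma$. Assume that $(\id,u_k)$ is $\delta_k$-saddle, where $\delta_k\to0$. Then a subsequence converges uniformly to a saddle graph.
\end{Prop}
\begin{proof}
We pass to subsequences freely. Let $\Sigma\subset\Dc\times K$ be the Hausdorff limit of the graphs. It suffices to show that each fibre $\Sigma_z\subset K$ is a single point. Then $\Sigma$ is the graph of a continuous map and the convergence is uniform.

For $s\in\K$ and $\eps>0$ there is $M$ such that $d(y,\gamma(s))\leq\eps+M(1-s\cdot z)$ for all $(z,y)$ in the graph of $\gamma$. This convex inequality extends to $\Sigma$. So $\Sigma_s=\{\gamma(s)\}$.

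Assume that some other fibre is not a point. We will find a line over which two sheets of $\Sigma$ are saddle sets, and then apply lemma~\ref{pair}.

\textbf{An extremal pair.} Let $Q:=\{(z,y,y')\,|\,y,y'\in\Sigma_z\}$ and let $(\xi_i)$ be dense in $Q$. On $\R^2\times Y\times Y$ consider the convex function
\[
\Phi:=d(y,y')+\sum_i2^{-i}c_i\,d(\cdot,\xi_i),\qquad c_i\in[0,\sigma].
\]
The number $\max_Q\Phi$ is convex in each $c_i$. So for almost every sequence $(c_i)$ all its partial derivatives exist. They determine the distances of any maximum point from all $\xi_i$. Hence we may assume that $\Phi_{|Q}$ has a unique maximum point $(z_0,y_+,y_-)$. For small $\sigma$ one has $y_+\neq y_-$, and so $z_0\in D$. We translate coordinates so that $z_0=0$.

Set $\chi_+:=\Phi(0,\cdot,y_-)-\max_Q\Phi$ and $\chi_-:=\Phi(0,y_+,\cdot)-\max_Q\Phi$. On $\Sigma_0$ the convex function $\chi_\pm$ is nonpositive and vanishes only at $y_\pm$. Let $t_\pm:=\max\{0,1+M\chi_\pm\}$ with $M$ large, and $\tau_\pm:=t_\pm\circ u_k$. There is a disc $B=\bar B(0,\rho)$ in the interior of the domain such that for large $k$
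\begin{equation}\label{phase}
\tau_+\tau_-=0\quad\text{and}\quad0\leq\tau_\pm\leq\tfrac54\quad\text{on }B.
\end{equation}
Choose $p^\pm_k\to0$ with $u_k(p_k^\pm)\to y_\pm$. Then choose $\eta_k\to0$ with $(\delta_k+|p_k^\pm|)/\eta_k\to0$. For unit vectors $e$ set
\[
G^\pm_e(z):=\tau_\pm(z)+\frac{e\cdot z}{\eta_k}.
\]
Uniformly in $e$ one has $G_e^\pm(p^\pm_k)\to1$ and $\cp(G^\pm_e)\to0$. This remains true after adding linear functions of bounded slope.

\textbf{Two thin crosscuts.} For each $e$ there is a path from $p_k^-$ to $\partial B$ on which $G^-_{-e}>\frac34$. By \eqref{phase} one has $G^+_e<\frac12$ on it. Apply lemma~\ref{wind} in $B$ to the functions $G_e^+-\frac34$. We find $e=e_k^+$ such that the component $C$ of $p_k^+$ in $B\cap\{G^+_e>\frac34\}$ does not contain $\rho e$. So $C$ misses the convex set $B\cap\{e\cdot z>\frac34\eta_k\}$. Therefore
\[
\tau_+>0,\qquad|e\cdot z|\leq\eta_k,\qquad G_e^+\leq2\qquad\text{on }C.
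\]
Let $x$ be the coordinate along $e^\perp$. Take an ascending path from $p_k^+$ on which $G_e^++2x/\rho>0.95$. While it is in $C$ it satisfies $x>-0.6\rho$. While $x\leq\rho/10$ it satisfies $G_e^+>\frac34$. So it reaches $\{x=\rho/10\}$ inside $C$. The same holds with $-x$ in place of $x$.

Hence a path $\alpha_k^+$ in $\{\tau_+>0\}$ crosses $B':=B(0,\rho/10)$ inside the strip $\{|e^+_k\cdot z|\leq\eta_k\}$. By symmetry there is such a path $\alpha_k^-$ in $\{\tau_->0\}$ for some $e_k^-$. The two paths are disjoint by \eqref{phase}. So both strips converge to the same line $\ell$.

\textbf{Conclusion.} Let $\Omega_k^\pm$ be the component of $p^\pm_k$ in $B'\cap\{\tau_\pm>\frac12\}$. Let $\Sigma^\pm\subset\Sigma$ be the limit of the graphs of $u_k$ over the closures of these sets. It contains $(0,y_\pm)$. Following ascending paths until they leave $\Omega_k^\pm$, we see that $\Sigma^\pm$ is a saddle set relative to its part where $t_\pm=\frac12$ or $z\in\partial B'$.

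The set $\Omega_k^\pm$ misses $\alpha_k^\mp$. So there is a linear function $n_\pm(z)$ with kernel $\ell$ which is nonpositive on $\Sigma^\pm$. Apply the definition of a saddle set to $\phi+M'n_\pm$ and let $M'\to\infty$. It follows that $\Sigma^\pm\cap(\ell\times Y)$ is a saddle set as well, relative to a set not containing $(0,y_\pm)$.

Now apply lemma~\ref{pair} to these two sets, where $h_1$ and $h_2$ are the coordinate along $\ell$. The pairs with $h_1=h_2$ have the same $z$ and thus form a subset of $Q$. So $\Phi$ has a strict maximum on them, which is a contradiction.
\end{proof}

\subsection{The Lipschitz estimate}
\begin{Prop}\label{lip}
Let $u:\Dc\to Y$ be a saddle graph such that $u_{|\K}$ is $L$-Lipschitz for the angular distance. Then for $r<1$ the map $u$ is $C_rL$-Lipschitz on $\bar B(0,r)$, where $C_r$ depends only on $r$.
\end{Prop}
\begin{proof}
Fix a large $N$ and let $s_j:=e^{2\pi ij/N}$, $j\in\mathbb Z/N\mathbb Z$. By lemma~\ref{ext} and proposition~\ref{cpt} there is $\lambda:\Dc\to\R^N$ such that $(u,\lambda)$ is a saddle graph and $\lambda_{j|\K}$ is the piecewise linear hat function at $s_j$. By the maximum principle
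\begin{equation}\label{lam}
\lambda_j\geq0,\qquad\sum\lambda_j=1,\qquad\Big|z-\sum\lambda_j(z)s_j\Big|\leq\frac{2\pi}N.
\end{equation}
For $p,q\in\Dc$ set $\Delta_{p,q}(j):=\sum_{i=1}^j(\lambda_i(p)-\lambda_i(q))$ and interpolate linearly to $\R/N\mathbb Z$. Summation by parts and the duality of $\ell^1$ and $\ell^\infty$ give
\begin{equation}\label{W}
W(p,q):=\frac{2\pi}N\min_{c\in\R}\sum_j|\Delta_{p,q}(j)-c|=\max\sum_jc_j(\lambda_j(p)-\lambda_j(q)).
\end{equation}
Here the maximum is over the cyclic sequences with $|c_{j+1}-c_j|\leq2\pi/N$ and $c_0=0$.

\begin{Cla}\label{cl1}
If $|p|,|q|\leq r$, then $W(p,q)\leq C_r|p-q|$.
\end{Cla}
\begin{Cla}\label{cl2}
For all $p,q\in\Dc$ and $c\in\R$ the set $\{\Delta_{p,q}>c\}$ is connected or empty.
\end{Cla}

Assume the claims hold. Let $(p,q)$ be a maximum point on $\Dc\times\Dc$ of
\[
F(p,q):=d(u(p),u(q))-L\,W(p,q)+\tfrac1N(|p|^2+|q|^2).
\]
Suppose that $p,q\in D$ and $W(p,q)>0$. Let $c$ be optimal in \eqref{W}. After possibly exchanging $p$ and $q$ the set $\{\Delta_{p,q}>c\}$ is nonempty. As $c$ is optimal it is not the whole circle. So it is an open arc $(a,b)$.

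Consider the pairs $(p',q')$ near $(p,q)$ for which $\Delta':=\Delta_{p',q'}$ satisfies $\Delta'(a)=\Delta'(b)$. This constraint has the form $h(\lambda(p'))=h(\lambda(q'))$ with $h$ linear. At the integers in $(a,b)$ one has $\Delta'>\Delta'(a)$ by continuity. At all other integers one has $\Delta'\leq\Delta'(a)$ by claim~\ref{cl2}. So on these pairs $\frac{2\pi}N\sum_j|\Delta'(j)-\Delta'(a)|$ is a linear function $\Lambda$ of $\lambda(p')-\lambda(q')$. It bounds $W$ from above, with equality at $(p,q)$. Hence
\[
d(u(p'),u(q'))-L\Lambda+\tfrac1N\big(|p'|^2+|q'|^2-|p'-p|^2-|q'-q|^2\big)
\]
has a strict local maximum at $(p,q)$ under the constraint. It is a convex function of the two points of the graph of $(u,\lambda)$. This contradicts lemma~\ref{pair}.

If $W(p,q)=0$, then $|p-q|\leq4\pi/N$ by \eqref{lam}. If one of the points, say $q$, lies on $\K$, then the maximum principle and \eqref{W} give
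\[
d(u(p),u(q))\leq L\sum_j\lambda_j(p)\angle(s_j,q)+\frac{2\pi L}N\leq L\,W(p,q)+\frac{4\pi L}N.
\]
As $u$ is uniformly continuous, in both cases $\max F\to0$ for $N\to\infty$. Together with claim~\ref{cl1} this proves the proposition.
\end{proof}

\begin{proof}[Proof of claim~\ref{cl1}]
Let $t:=\sum c_j\lambda_j$, where $(c_j)$ is optimal in \eqref{W}. Then $|t|\leq\pi$ and $t_{|\K}$ is $1$-Lipschitz. Choose $\eta=\eta(r)>0$ with $(r+2\pi\eta)^2+\eta^2<1$, and assume $\eta W(p,q)>|p-q|$.

For $e\in\K$ let $g_e(z):=e\cdot z+\eta t(z)-c_e$, where $c_e$ is such that $g_e(p)=-g_e(q)$. Then $g_e(p)>0>g_e(q)$ and $\cp(\pm g_e)=0$. On $\K$ the function $g_e$ has the sign of $e\cdot z$ where $|e\cdot z|>r+2\pi\eta$, and it is strictly monotone on the two remaining arcs. So $\K\cap\{g_e>0\}$ is an arc containing $e$. This contradicts lemma~\ref{wind} with $a(e)=e$.
\end{proof}

\begin{proof}[Proof of claim~\ref{cl2}]
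Otherwise there are integers $a_1,b_1,a_2,b_2$ in this cyclic order with $\Delta_{p,q}(a_i)\leq c<\Delta_{p,q}(b_i)$. Consider the closed chain of cyclic intervals
\[
(a_1,b_1]\subset(a_1,b_2]\supset(a_2,b_2]\subset(a_2,b_1]\supset(a_1,b_1].
\]
For each such interval $I$ the function $t_I:=\sum_{j\in I}\lambda_j$ satisfies $t_I(p)>t_I(q)$. Linear interpolation gives a loop $(t_\theta)$ of functions with $t_\theta(q)<t_\theta(p)\leq1$ and $\cp(\pm t_\theta)=0$. Their superlevel sets on $\K$ are connected, because consecutive intervals are nested.

Let the loop pause at the second and the fourth interval. During these pauses move a point $a(\theta)$ forward along $\K$, first from $s_{b_1}$ to $s_{b_2}$ and then on to $s_{b_1}$. Then $t_\theta(a(\theta))=1$ for all $\theta$, and $a$ has degree one. This contradicts lemma~\ref{wind} for $g_\theta:=t_\theta-\frac12(t_\theta(p)+t_\theta(q))$.
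\end{proof}

\begin{proof}[Proof of theorem~\ref{t2}]
By lemma~\ref{ext} there are maps $w_k:\Dc\to\R^2$ with $w_{k|\K}=\id$ such that $(w_k,f)$ is $\frac1k$-saddle. By lemma~\ref{homeo} there are homeomorphisms $j_k$ fixing $\K$ with $w_k\circ j_k\to\id$ uniformly. So $(\id,f\circ j_k)$ is $\delta_k$-saddle with $\delta_k\to0$. Now apply propositions~\ref{cpt} and~\ref{lip}.
\end{proof}

\section{Approximation by polyhedral discs}\label{s4}
In this section $u:\Dc\to Y$ is a saddle graph with Lipschitz boundary values. Let $\Pi\subset D$ be the regular $N$-gon with vertices $(1-\frac1N)s_j$. Let $\gamma_N:\partial\Pi\to Y$ send these vertices to the points $u(s_j)$ and the sides to constant speed geodesics. By proposition~\ref{lip} the map $u$ is Lipschitz on $\Pi$.

\subsection{Balanced maps}
Let $\Gamma$ be the $1$-skeleton of a triangulation of $\Pi$ by straight triangles. We call $v:\Gamma\to Y$ \textit{balanced} if the following conditions hold.
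\begin{enumerate}
\item $v=\gamma_N$ on $\partial\Pi$, and $v$ is a constant speed geodesic on each edge.
\item For each interior vertex $p$ the point $(p,v(p))$ is a barycenter, with positive weights, of the points $(q,v(q))$ where $q$ is adjacent to $p$.
\end{enumerate}

\begin{Lem}\label{blip}
All balanced maps are $K$-Lipschitz for the Euclidean distance on $\Gamma$, where $K$ depends only on $\Pi$ and $\gamma_N$.
\end{Lem}
\begin{proof}
For a side $E$ of $\Pi$ let $\psi_E$ be the distance in $\R^2\times Y$ from the graph of $\gamma_{N|E}$. Let $\ell_E$ be the affine function which on $\Pi$ measures the distance from the line through $E$. Choose $K_0$ such that $\psi_E\leq K_0\ell_E$ on the graph over the vertices of $\Pi$. As $\psi_E-K_0\ell_E$ is convex, Jensen's inequality extends this bound to the whole graph of $v$. Since $\gamma_N$ is Lipschitz, we get $K$ such that $d(v(p),v(q))\leq K|p-q|$ for $p\in\Gamma$ and $q\in\partial\Pi$.

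Assume that $d(v(p),v(q))-K|p-q|$ has a positive maximum. Among the maximum points choose one for which $|p|^2+|q|^2$ is largest. Then $p\neq q$ and neither point lies on $\partial\Pi$. Let $h$ be a nonconstant affine function vanishing at $p$ and $q$.

Condition \eqref{ang} is preserved if one slides an atom towards the barycenter and rescales its weight accordingly. So for small $t>0$ the point $(p,v(p))$ is the barycenter of a measure on nearby points of the graph at which $h\in\{-t,0,t\}$. This measure is not a Dirac measure, and it gives the same mass $m_p$ to $\{h=t\}$ and $\{h=-t\}$. The same holds at $q$.

Assume $m_p\leq m_q$. Mixing the measure at $q$ with the Dirac measure we achieve $m_p=m_q$. Then the two measures have a coupling $(p',q')$ with $h(p')=h(q')$. So $p'-q'$ is a positive multiple of $p-q$, and
\[
\E|p'-q'|=|p-q|,\qquad\E\,d(v(p'),v(q'))\geq d(v(p),v(q)).
\]
Hence all pairs $(p',q')$ are maximum points. But $\E(|p'|^2+|q'|^2)>|p|^2+|q|^2$, which is a contradiction.
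\end{proof}

For $\eta>0$ map $\Gamma$ to $\R^2\times Y$ by $p\mapsto(\eta p,v(p))$. Each triangle becomes a nondegenerate geodesic triangle. Let $M^\eta$ be the disc glued from the Euclidean comparison triangles and $\iota:\Pi\to M^\eta$ the piecewise affine homeomorphism.

\begin{Lem}\label{bcat}
If $v$ is balanced, then $M^\eta$ is $\CAT(0)$. There is a $1$-Lipschitz map $\bar v:M^\eta\to Y$ with $\bar v\circ\iota=v$ on $\Gamma$.
\end{Lem}
\begin{proof}
The map $\bar v$ is obtained by majorizing each triangle and projecting to $Y$.

At an interior vertex consider the angles in $\R^2\times Y$ between consecutive edges. Assume their sum is less than $2\pi$. Then the directions of the edges lie on a closed curve of length less than $2\pi$ in the space of directions, which is $\CAT(1)$. By the majorization theorem for $\CAT(1)$ spaces they lie in a ball of radius less than $\frac\pi2$. This contradicts \eqref{ang}.

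Comparison angles are at least as large as these angles. So all interior cone angles of the disc $M^\eta$ are at least $2\pi$, and $M^\eta$ is $\CAT(0)$ by \cite[chapter~II.5]{BH99}.
\end{proof}

\subsection{Harmonic maps of an elliptic operator}
Let $Y^\omega\supset Y$ be an ultrapower of $Y$. It is a $\CAT(0)$ space. For a Lipschitz map $v:\Pi\to Y^\omega$ and $y\in Y$ set
\[
H_y:=d^2(v,y),\qquad T_y:=D^2H_y-2g_v.
\]
So $T_y$ is a matrix valued distribution in the interior of $\Pi$. We write $a:b:=\sum a_{ij}b_{ij}$.

\begin{Lem}\label{evi}
Let $a$ be a smooth field of positive definite symmetric matrices on $\Pi$ which is a constant multiple of the identity near $\partial\Pi$. Then there are balanced maps $v_n$ with mesh tending to zero whose ultralimit $v:\Pi\to Y^\omega$ satisfies
\[
a:T_y\geq0\quad\text{for all }y\in Y.
\]
\end{Lem}
\begin{proof}
By uniformization there is a homeomorphism $Z$ from the unit equilateral triangle onto $\Pi$ which in the interior is a conformal diffeomorphism for the metric $a^{-1}$. We let it send the three corners to vertices of $\Pi$. It transforms $a:D^2$ into a positive multiple of $\mathcal L=\Delta+b\cdot\nabla$, where $b$ is smooth and compactly supported in the interior. In particular $\mathcal LZ=0$.

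Take the triangular lattice $(\zeta_i)$ of mesh $\frac1n$. For an interior vertex $\zeta_i$ and its six neighbours set
\[
\mu_{ij}:=\tfrac16\big(1+\tfrac12b(\zeta_i)\cdot(\zeta_j-\zeta_i)\big).
\]
For large $n$ these weights are positive. For smooth $\psi$ one has
\begin{equation}\label{cons}
4n^2\sum_j\mu_{ij}(\psi(\zeta_j)-\psi(\zeta_i))=\mathcal L\psi(\zeta_i)+O(1/n).
\end{equation}
On the boundary vertices let $Z_n$ be a cyclically ordered injection into $\partial\Pi$. We choose it to hit all vertices of $\Pi$, to agree with $Z$ at the corners and to converge uniformly to $Z$. Extend it by $Z_n(\zeta_i)=\sum_j\mu_{ij}Z_n(\zeta_j)$ and then affinely to the triangles.

By Floater's version of Tutte's theorem \cite{Flo03}, such a convex combination map is a homeomorphism onto $\Pi$ provided that no interior edge with both endpoints on the boundary is mapped into $\partial\Pi$. There are three such edges, each cuts off a corner, and so the condition holds.

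Moreover $Z_n\to Z$ uniformly. Near the boundary this follows from the discrete maximum principle and the usual exterior ball barriers. In the interior it then follows from \eqref{cons} by comparison with a smooth strict subsolution.

Let $v_n$ be the balanced map on this triangulation of $\Pi$ with weights $\mu_{ij}$. It is obtained by iterating the barycenter map, as in the proof of lemma~\ref{web}. By lemma~\ref{blip} the ultralimit $v$ is $K$-Lipschitz. With $y_i:=v_n(Z_n(\zeta_i))$ inequality \eqref{var} reads
\[
\sum_j\mu_{ij}\big(d^2(y_j,y)-d^2(y_i,y)\big)\geq\sum_j\mu_{ij}\,d^2(y_i,y_j).
\]
Multiply by $\frac{\sqrt3}2\theta(\zeta_i)$, where $\theta\geq0$ is a test function, and sum over $i$. After summation by parts the left side converges along $\omega$ to $\frac14\int(H_y\circ Z)\,\mathcal L^*\theta$. By lower semicontinuity of energy along the lattice lines the limit of the right side is at least
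\[
\frac16\sum_e\int\theta\,g_{v\circ Z}(e,e)=\frac12\int\theta\tr g_{v\circ Z},
\]
where $e$ runs over the six unit lattice directions. So $\mathcal L(H_y\circ Z)\geq2\tr g_{v\circ Z}$. This is the assertion in conformal coordinates.
\end{proof}

\subsection{The choice of the operator}
\begin{Prop}\label{app}
Assume $d(u,\gamma_N)<\frac\tau2$ on $\partial\Pi$. Then there are balanced maps of arbitrarily small mesh which are uniformly $3\tau$-close to $u$.
\end{Prop}
\begin{proof}
Let $K$ be as in lemma~\ref{blip}. Choose a slightly smaller concentric polygon $\Pi'$ such that every $K$-Lipschitz map $v:\Pi\to Y^\omega$ extending $\gamma_N$ satisfies
\begin{equation}\label{bd}
d(u,v)\leq\tfrac\tau2\quad\text{outside the interior of }\Pi'.
\end{equation}

\textbf{Construction of the operator.} By lemma~\ref{web} there are webs converging to the graph of $u$ whose ends approach the graph of $u_{|\K}$. On the $k$-th web choose a finite set of vertices which contains the endpoints of all segments and is $\frac1k$-dense in each of them. Every vertex over $\Pi'$ is the barycenter of its two neighbours on some segment.

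The corresponding weights define a random walk $(X_i,U_i)\in\R^2\times Y$. We stop it when $X_i\notin\Pi'$. By \eqref{var} the expected number of steps is finite. We choose the initial laws so that $X_0$ converges in law to the normalized Lebesgue measure $\nu$ on $\Pi'$. With $V_i:=X_{i+1}-X_i$ define the matrix valued measures
\[
A_k:=\E\sum_iV_i\otimes V_i\;\delta_{X_i}.
\]
As $(X_i)$ is a martingale in $D$, the mass of $\tr A_k$ is at most $1$. So a subsequence converges weakly to a positive semidefinite measure $A$ on $\Pi'$. From now on $A$ is fixed.

Let $\rho\geq0$ be an even mollifier supported in $D$ and $\rho_\eps:=\eps^{-2}\rho(\cdot/\eps)$. For small $\eps,\eta>0$ let $v$ be given by lemma~\ref{evi} for
\[
a:=A*\rho_\eps+\eta\,\mathrm{Id}.
\]
We show that $d(u,v)\leq2\tau$ if first $\eps$ and then $\eta$ is chosen small enough. As the maps $v_n$ are uniformly Lipschitz, this proves the proposition. Below $C$ denotes constants independent of $\eps$ and $\eta$, and $C_\eps$ denotes constants independent of $\eta$.

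\textbf{Comparison along the walk.} For $x$ near $\Pi'$ and $y$ near $u(\Dc)$ set
\[
\Psi(x,y):=(H_y*\rho_\eps)(x),\qquad S(x,y):=(T_y*\rho_\eps)(x).
\]
Both are continuous. By \eqref{quad} the difference $\Psi(x',y')-\Psi(x,y)$ is at least
\begin{multline*}
\big[\Psi(x,y')-\Psi(x,y)-d^2(y,y')\big]\\
+\Big[\Psi(x',y)-\Psi(x,y)-\int\rho_\eps(\xi)\,d^2(v(x'+\xi),v(x+\xi))\,d\xi\Big].
\end{multline*}
Apply this to a step of the walk and take conditional expectations. The first bracket contributes a nonnegative amount by \eqref{var}. With $V:=x'-x$ the integral in the second bracket is at most $\int_0^1(g_v*\rho_\eps)(x+sV)(V,V)\,ds$. So by Taylor's formula the second bracket contributes at least
\[
\tfrac12\,S(x,y):\E(V\otimes V)-C_\eps\E|V|^3.
\]

Let $\Phi(t):=\max\{0,t-\tau^2\}^2$ and $\vartheta(x):=\Phi'(\Psi(x,u(x)))$. The function $\vartheta$ is nonnegative, bounded by $C$ and $C$-Lipschitz. For small $\eps$ and large $k$ the value $\Phi(\Psi)$ at the end of the walk is zero by \eqref{bd}. Use $\Phi(t')-\Phi(t)\geq\Phi'(t)(t'-t)$, sum over all steps and let $k\to\infty$. This gives
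\begin{equation}\label{main}
2\int\Phi(\Psi(x,u(x)))\,d\nu(x)\leq-I,\qquad I:=\int\vartheta(x)\,S(x,u(x)):dA(x).
\end{equation}

\textbf{The commutator.} Let $m$ be the sum of $\tr A$ and Lebesgue measure. Write $A=\alpha\,m$ and set
\[
m_\eps:=m*\rho_\eps\geq1,\qquad\alpha_\eps:=\frac{A*\rho_\eps}{m_\eps},\qquad B(z,x):=\rho_\eps(z-x)\big(\alpha(x)-\alpha_\eps(z)\big).
\]
Then $|\alpha|,|\alpha_\eps|\leq1$ and
\begin{equation}\label{zero}
\int B(z,x)\,dm(x)=0\quad\text{for all }z.
\end{equation}
In all following integrals $x$ runs over the $2\eps$-neighbourhood of $\Pi'$. We have $I=I_0+I_1$, where
\begin{align*}
I_0&:=\int\vartheta(x)\,\langle T_{u(x)},\rho_\eps(\cdot-x)\,\alpha_\eps\rangle\,dm(x),\\
I_1&:=\int\vartheta(x)\,\langle T_{u(x)},B(\cdot,x)\rangle\,dm(x).
\end{align*}
Since $\alpha_\eps=(a-\eta\,\mathrm{Id})/m_\eps$ and $v$ is $K$-Lipschitz, lemma~\ref{evi} gives $I_0\geq-C_\eps\eta$.

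By \eqref{quad} one has $|\nabla H_y-\nabla H_{y'}|\leq2K\,d(y,y')$ almost everywhere. Recall that $u$ is Lipschitz on $\Pi$. So $G(z,x):=\vartheta(x)\nabla H_{u(x)}(z)$ has a version which is $C$-Lipschitz in $x$ for almost every $z$. Integrate by parts once in $I_1$ and use \eqref{zero} to replace $G(z,x)$ by $G(z,x)-G(z,z)$. We get
\[
|I_1|\leq C\iint\big(\eps\,|\dv_zB|+|B|\big)\,dz\,dm(x).
\]
One has
\[
\dv_zB=(\alpha(x)-\alpha_\eps(z))\nabla\rho_\eps(z-x)-\rho_\eps(z-x)\dv\alpha_\eps(z).
\]
By \eqref{zero} the two terms have the same integral in $x$, and the direction of the second does not depend on $x$. Hence
\begin{equation}\label{com}
|I_1|\leq C\iint\big(\eps|\nabla\rho_\eps|+\rho_\eps\big)(z-x)\,|\alpha(x)-\alpha_\eps(z)|\,dz\,dm(x).
\end{equation}

The integral $E_\eps:=\iint|B|\,dz\,dm$ tends to zero with $\eps$. This is clear if $\alpha$ is continuous. It follows in general by approximation in $L^1(m)$, because $\alpha\mapsto\alpha_\eps$ is a contraction from $L^1(m)$ to $L^1(m_\eps\,dz)$.

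The gradient of $\rho$ vanishes where $\rho$ does. So for each $\sigma>0$ there is $C_\sigma$ with $|\nabla\rho|\leq C_\sigma\rho+\sigma$ on $D$. Thus the right side of \eqref{com} is at most $C(C_\sigma+1)E_\eps+C\sigma$. It follows that $I_1\to0$ for $\eps\to0$, uniformly in $\eta$.

So the left side of \eqref{main} can be made arbitrarily small. The function $\Psi(x,u(x))$ is $C$-Lipschitz and differs from $d^2(u(x),v(x))$ by at most $C\eps$. Hence $d(u,v)\leq2\tau$ on $\Pi'$ for suitable $\eps$ and $\eta$. By \eqref{bd} this holds on all of $\Pi$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{t3}]
By theorem~\ref{t2} we may assume that $f=u$ is a saddle graph. For $N\to\infty$ the radial homeomorphism $\Dc\to\Pi$ tends to the identity and $\sup_{\partial\Pi}d(u,\gamma_N)\to0$.

For each $N$ take a balanced map from proposition~\ref{app}, with $\tau\to0$ and with mesh so small that $(K+1)$ times the mesh tends to zero. Apply lemma~\ref{bcat} with $\eta=\frac1N$, and let $\iota_N$ be the radial homeomorphism followed by $\iota$. The diameters of the triangles of $M^\eta$ tend to zero. So $\bar v\circ\iota_N\to u$ uniformly.

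The image under $\iota_N$ of the arc from $s_j$ to $s_{j+1}$ has length at most $d(u(s_j),u(s_{j+1}))+2\pi/N^2$. Moreover $\iota$ has constant speed on each side of $\Pi$. This gives the assertions on the boundary curves.
\end{proof}

\section{Limits of the polyhedral discs}\label{s5}
\subsection{Nonpositive curvature}
Let $f=\bar f\circ P_f$ be the factorization of a saddle disc through $|Z_f|$. We use the following facts from \cite[sections~2 and~3]{PS19a}.
\begin{enumerate}
\item The map $P_f$ is continuous and has connected fibres, and $\bar f$ preserves the lengths of curves.
\item The metric components of $X_f$ are complete and geodesic.
\item If for every $y\in Y$ each component of $\Dc\setminus f^{-1}(y)$ meets $\K$, then $|Z_f|$ is a disc retract with boundary curve $P_{f|\K}$.
\end{enumerate}
The hypothesis of the last statement holds because $\cp(d(f,y))=0$.

\begin{Prop}\label{maj}
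Let $\kappa\leq0$ and let $f$ be a saddle disc in a $\CAT(\kappa)$ space such that $f_{|\K}$ is Lipschitz. Then there are a compact $\CAT(\kappa)$ space $M$, a curve $\beta:\K\to M$ and a $1$-Lipschitz surjection $q:M\to X_f$ such that $q\circ\beta=P_{f|\K}$ and $l(\beta_{|I})=l(f_{|I})$ for all arcs $I$.
\end{Prop}
\begin{proof}[Proof for $\kappa=0$]
Take $M_k,\iota_k,f_k$ from theorem~\ref{t3} and set $\eps_k:=\sup d(f,f_k\circ\iota_k)$. The $\CAT(0)$ discs $M_k$ satisfy the Euclidean isoperimetric inequality and have uniformly bounded boundary length. Such a family is precompact in Gromov--Hausdorff space by \cite[theorem~1.1]{Cre19}, or by the compactness lemma of \cite{PS19a}. So we may assume that $M_k$ converges to a compact $\CAT(0)$ space $M$ and $\iota_{k|\K}$ to a curve $\beta$. Then $l(\beta_{|I})\leq l(f_{|I})$.

Pulling back geodesics of $M_k$ to $\Dc$ gives
\[
|d_f|(x,x')\leq d(\iota_k(x),\iota_k(x'))+2\eps_k.
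\]
So a subsequence of $P_f\circ\iota_k^{-1}$ converges to a $1$-Lipschitz surjection $q:M\to|Z_f|$ with $q\circ\beta=P_{f|\K}$. This also gives $l(\beta_{|I})\geq l(f_{|I})$. As $M$ is geodesic, $q$ is $1$-Lipschitz as a map to $X_f$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{t1} from proposition~\ref{maj}]
Let $J$ be a geodesic triangle in $X_f$ which is a Jordan curve. In the mapping cylinder of $P_{f|\K}:\K\to|Z_f|$ it bounds a closed disc $\Omega$. The attached half open annulus is connected, misses $J$ and contains the boundary circle. So $\Omega\subset|Z_f|$, and the interior of $\Omega$ misses $P_f(\K)$.

Let $j:\Dc\to\Omega$ be a homeomorphism which parametrizes $J$ with constant speed, and set $f':=\bar f\circ j$. For open $U\subset D$ the set $P_f^{-1}(j(U))$ is an open subset of $D$, and $P_f$ maps its boundary into $j(\partial U)$. So $f'$ is a saddle disc with Lipschitz boundary. Preimages of connected sets under $P_f$ are connected. Hence $j$ induces a $1$-Lipschitz map $X_{f'}\to X_f$.

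By proposition~\ref{maj} there is thus a $1$-Lipschitz map from a $\CAT(\kappa)$ space $M$ to $X_f$ which maps a closed curve $\beta$ onto $J$ and preserves its arc length. Then $\beta$ is a geodesic triangle with the same side lengths. So $J$ satisfies the $\CAT(\kappa)$ comparison.

Two different geodesics with the same endpoints would contain a Jordan bigon. Viewed as a triangle it would violate the comparison. So geodesics in $X_f$ are unique. Hence every geodesic triangle is a tripod, or a Jordan triangle with segments attached at its vertices. In the latter case attach the same segments to $M$ and argue as before. So all metric components are $\CAT(\kappa)$.

Now let $l(f_{|\K})=L<\infty$. After a homeomorphism of $\Dc$ we may assume that $f_{|\K}$ is Lipschitz. By proposition~\ref{maj} the space $X_f$ is compact and has finite distances. So it is homeomorphic to the disc retract $|Z_f|$.

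Majorize its boundary curve by a plane convex set of perimeter $L$. The majorizing map is onto, because the boundary circle of the mapping cylinder is not contractible in the complement of an interior point. So $\mathcal H^2(X_f)\leq L^2/4\pi$ by the isoperimetric inequality in the plane. Finally $\bar f:X_f\to f(\Dc)$ is $1$-Lipschitz and onto.
\end{proof}

\subsection{Negative curvature}
It remains to prove proposition~\ref{maj} for $\kappa<0$. Only the discs of lemma~\ref{bcat} have to be modified.

\begin{proof}[Proof of proposition~\ref{maj} for $\kappa<0$]
Fix a balanced map $v$ and $\kappa'\in(\kappa,0)$. Call a triangle of the triangulation \textit{thick} if the side lengths of its image under $v$ satisfy the strict triangle inequalities. In $M^\eta$ replace each thick triangle by the triangle of curvature $\kappa'$ with the same side lengths.

For $\eta\to0$ the angles of a thick triangle in $\R^2\times Y$ converge to its angles in $Y$. These are at most the $\kappa$-comparison angles, and hence strictly smaller than the $\kappa'$-comparison angles. So for small $\eta$ the cone angles are still at least $2\pi$, and the modified disc $M^\eta$ is $\CAT(0)$. Majorization now gives a map $\bar v:M^\eta\to Y$ extending $v$ whose Lipschitz constant is at most $1+o(1)$.

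The triangles of $M^\eta$ are locally convex and hence convex. Let $M^0$ be a subsequential Gromov--Hausdorff limit for $\eta\to0$. It is a $\CAT(0)$ space covered by finitely many convex sets, each of which is a triangle of curvature $\kappa'$ or a possibly degenerate segment. Interior points of the triangles belong to no other of these sets. So two of the sets meet in at most a segment contained in a side of each.

After subdivision $M^0$ is therefore a finite polyhedral complex modelled on the plane of curvature $\kappa'$. Being uniquely geodesic it is $\CAT(\kappa')$ by \cite[theorem~II.5.4]{BH99}.

Use these discs in the proof of theorem~\ref{t3}, with $\kappa'\to\kappa$ and with $\eta$ small enough at each stage. The conclusion of that theorem persists, except that now $\Lip(f_k)\leq1+o(1)$ and the pieces of $M_k$ may be hyperbolic. In addition the Gromov--Hausdorff distance from $M_k$ to a $\CAT(\kappa_k)$ space tends to zero, where $\kappa_k\to\kappa$. So the proof for $\kappa=0$ applies and yields a limit $M$ which is $\CAT(\kappa)$.
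\end{proof}

\end{document}
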